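# Linear equations in a multiplicative group: the order of the exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a field of characteristic $0$, let $n\ge2$, and let $\Gamma$ be a subgroup of $(K^*)^n$ whose coordinate projections all have rank at most $d$. We show that $a_1x_1+\dots+a_nx_n=1$ has at most $n^{cn(d+1)}$ nondegenerate solutions in $\Gamma$, where $c$ is an absolute constant. Apart from the value of $c$, this is best possible for all large $n$ and all $d\ge0$ simultaneously.

## 1. Introduction

Throughout, $K$ is an algebraically closed field of characteristic $0$ and $n\ge 2$. Given a subgroup $\Gamma$ of $(K^*)^n$ and $a_1,\dots,a_n\in K^*$, consider the equation
$$a_1x_1+\dots+a_nx_n=1,\qquad \mathbf x\in\Gamma. \tag{1.1}$$
A solution is *nondegenerate* if no nonempty subsum on the left vanishes. Let $A(a_1,\dots,a_n;\Gamma)$ be the number of such solutions. Evertse, Schlickewei and Schmidt [9] bounded it by $\exp((6n)^{3n}(r+1))$ when $\Gamma$ has rank $r$.

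By the *coordinate rank* of $\Gamma$ we mean the largest rank $d$ of its $n$ projections to $K^*$. Thus $d\le r\le nd$. The letters $c_1,c_2,\dots$ denote effectively computable absolute constants.

**Theorem 1.1.** *If $\Gamma$ has coordinate rank at most $d$, then*
$$A(a_1,\dots,a_n;\Gamma)\le n^{c_1n(d+1)}. \tag{1.2}$$

There is no restriction on the relative size of $n$ and $d$, and the coordinates may lie in unrelated groups.

As in [9], let $A(n,r)$ be the maximum of $A(a_1,\dots,a_n;\Gamma)$ over all coefficients and all $\Gamma$ of rank $\le r$. Let $A'(n,d)$ be the maximum when all unknowns lie in one subgroup of $K^*$ of rank $\le d$. Already for these groups, the exponent in (1.2) has the right order in the whole range.

**Theorem 1.2.** *There is an absolute constant $n_0$ such that for all $n\ge n_0$ and all $d\ge0$,*
$$n^{n(d+1)/8}\le A'(n,d)\le n^{c_1n(d+1)}.$$

The best published general bound is $A(n,r)\le(8n)^{4n^4(n+r+1)}$, due to Amoroso and Viada [1]. It gives $\log A'(n,d)\ll n^5(d+1)\log n$, which exceeds the true order by a factor $n^4$. Evertse obtained $2^{35n^4s}$ for $S$-units with $|S|=s$ [6], and $(n+1)^{3(n+1)^2}$ for roots of unity [7]. For these two cases, (1.2) gives $n^{c_1ns}$ and $n^{c_1n}$. For $n=2$, the explicit bound of Beukers and Schlickewei [3] remains preferable. The lower bound in Theorem 1.2 comes from known constructions: the one of Bloom, Sawin, Schildkraut and Zhelezov [5] for $d\ge1$, and the example with roots of unity in [9] for $d=0$.

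For the total rank, the two theorems give
$$n^{(n+r)/16}\le A(n,r)\le n^{c_1n(r+1)}\qquad(n\ge n_0).$$
It is natural to expect that $A(n,r)\le n^{O(n+r)}$. Theorem 1.1 proves such a bound for groups with $nd\ll n+r$, for instance for products of $n$ groups of comparable rank. We have not been able to prove it for arbitrary $\Gamma$.

The argument of [9] finds one new linear relation at a time, and each time it pays for locating all $n$ coordinates approximately. We keep all the relations found so far. When $k$ new relations appear, only $O(k)$ coordinates need to be located at full cost. The others are confined to sets with many linear relations of small height, which are counted in Section 7. The total cost is charged to a potential of size $O(n\log n)$ attached to the system of relations. The Subspace Theorem is applied only to equations with at most $k+2$ terms, so its exponential dependence on the dimension does no harm.

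The main outside results used are the interval theorem of Evertse and Ferretti [8] and Tutte's linking theorem [14]. Splitting along vanishing subsums and covering by cones are taken from [9]. The weightings of Section 5 are Fujishige's lexicographically optimal bases [11]. Section 7 uses Lewis's change of density [13] and a greedy selection in the spirit of [2]. Section 10 uses the energy estimate behind the equidistribution of small points [4], [10].

## 2. Algebraic points

Let $J$ be an index set with $N\ge2$ elements. Vectors in $\overline{\mathbb Q}^J$ are multiplied and divided coordinatewise. For $I\subset J$, let $\overline{\mathbb Q}^I$ be the space of vectors supported in $I$, and let $\mathbf x_I$ be the projection of $\mathbf x$ to it.

For a number field $F$, let $\|\cdot\|_v$ be its absolute values, normalized as in [9]. For nonzero $\mathbf x\in F^J$ put $h(\mathbf x)=\sum_v\log\max_j\|x_j\|_v$. For $\alpha\in F^*$ put $h(\alpha)=h(1,\alpha)=\frac12\sum_v|\log\|\alpha\|_v|$. When the coordinates involved are nonzero,
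$$h(\mathbf x\mathbf y)\le h(\mathbf x)+h(\mathbf y),\qquad h(x_i/x_j)\le h(\mathbf x)\le\sum_l h(x_l/x_j).$$

A *point* is an element of $(\overline{\mathbb Q}^*)^J$ taken up to a scalar factor. A point $\mathbf x$ of a linear subspace $V\subset\overline{\mathbb Q}^J$ is *nondegenerate* if $\mathbf x_I\notin V$ for every proper nonempty $I\subset J$. A finite set $\Sigma$ of points is *$d$-admissible* if, for each pair $i,j$, the numbers $x_i/x_j$ $(\mathbf x\in\Sigma)$ lie in one coset of a group of rank $\le d$. The *diameter* of a set of points, or of numbers, is the maximum of $h(\mathbf x'/\mathbf x)$ over its pairs.

The induction requires systems of equations, so we prove the following.

**Theorem 2.1.** *A $d$-admissible set of nondegenerate points of a linear subspace of $\overline{\mathbb Q}^N$ has at most $N^{c_2N(d+1)}$ elements.*

## 3. Deduction of Theorem 1.1 from Theorem 2.1

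It suffices to bound a finite set of nondegenerate solutions. We specialize as in [9, §3]. Consider the $\overline{\mathbb Q}$-algebra generated by the $a_j$, the coordinates of the solutions, their nonzero differences, the subsums in (1.1), and the inverses of all these. By the Nullstellensatz it has a homomorphism to $\overline{\mathbb Q}$. This maps our solutions to distinct nondegenerate solutions and does not raise the coordinate rank. So we may take $K=\overline{\mathbb Q}$.

The points $(1,x_1,\dots,x_n)$ are nondegenerate on the hyperplane $x_0=a_1x_1+\dots+a_nx_n$, because of a vanishing subsum and its complement, one does not involve $x_0$. They form a $2d$-admissible set. Theorem 2.1 now gives (1.2). ∎

## 4. Proof of Theorem 1.2

Only the lower bound remains. For $d=0$, choose a prime $p$ with $n/2<p\le n$ and consider
$$-x_1-\dots-x_{p-1}+nx_p+\dots+nx_n=1+n(n-p+1).$$
Take $x_p=\dots=x_n=1$, and let $x_1,\dots,x_{p-1}$ be any ordering of the primitive $p$-th roots of unity. These solutions are nondegenerate, and $(p-1)!\ge n^{n/8}$ for large $n$.

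For $d\ge1$ we follow [5]. Some real quadratic field has an infinite $2$-class field tower [12]. Hence there are totally real fields of every degree $D=2^j\ge2$ with bounded root discriminant. Choose $D$ with $(d+1)/2<D\le d+1$ and fix a real embedding.

By [5, §3], such a field has at least $(c_3n)^{D-1}$ positive units $u$ with $|\log|\sigma u||\le n$ for all embeddings $\sigma$. It has at most $(3ne^n)^D$ integers with all conjugates bounded by $ne^n$. So for large $n$ some integer has at least
$$(c_3n)^{n(D-1)}(3ne^n)^{-D}\ge n^{n(D-1)/2}\ge n^{n(d+1)/8}$$
representations as a sum of $n$ positive units. These are nondegenerate, and the unit group has rank $D-1\le d$. ∎

## 5. A reduction

Fix an integer $q\ge q_0$, where $q_0$ is a sufficiently large absolute constant, and put
$$L=\log q,\qquad P=q^9.$$
All index sets will have $N\le q$ elements.

Let $V\subset\overline{\mathbb Q}^J$ contain a nondegenerate point. Let $\mathbf a_j$ be the image of the $j$-th unit vector in $\overline{\mathbb Q}^J/V$. Then $\mathbf a_j\ne0$, and $V$ is the space of linear relations among the $\mathbf a_j$. Write $\operatorname{rk}I$ for the dimension of the span of $\{\mathbf a_j:j\in I\}$, and put $m=\operatorname{rk}J$. Words such as "independent" and "basis", applied to sets of indices, refer to these vectors.

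A *weighting* of $V$ is a family of positive numbers $\rho_j$ such that $\rho(I):=\sum_{j\in I}\rho_j\le\operatorname{rk}I$ for all $I$. For example, $\rho_j=1/N$ is a weighting. The unique weighting that maximizes $\prod\rho_j$ is called *optimal*. With the optimal weighting, put
$$\Phi(V)=(\dim V-1)L+8(N-2)L+N\log N+\sum_j\log(1/\rho_j).$$
Then $0\le\Phi(V)\le11NL$. Taking $q=\max(N,q_0)$, we see that Theorem 2.1 follows from the next statement.

**Proposition 5.1.** *Put $\Lambda=c_4(d+1)$. A $d$-admissible set $\Sigma$ of nondegenerate points of $V$ satisfies $|\Sigma|\le\exp(\Lambda\Phi(V))$.*

We use induction on $N$ and, for fixed $N$, on $\dim V$. The case $\dim V=1$ is trivial, so let $\dim V\ge2$ and hence $N\ge3$. The constant $c_4\ge1$ is chosen in Section 11, and $c_5,c_6,\dots$ do not depend on it.

**Lemma 5.2.** *For the optimal weighting, every set $I=\{j:\rho_j\le\alpha\}$ is tight, that is, $\rho(I)=\operatorname{rk}I$.*

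*Proof.* By submodularity of the rank, unions and intersections of tight sets are tight. Each $j$ lies in a tight set, since otherwise $\rho_j$ could be increased. Let $I_j$ be the smallest one. If some $i\in I_j$ had $\rho_i>\rho_j$, moving a little weight from $i$ to $j$ would give a weighting with a larger product. So $I$ is the union of the $I_j$ with $j\in I$. ∎

**Lemma 5.3.** *Let $J=S\cup U$ be a partition into nonempty sets. Let $\rho_j>0$ satisfy $\rho(I)\le\operatorname{rk}I$ for $I\subset S$, and $\rho(I)\le\operatorname{rk}(S\cup I)-\operatorname{rk}S$ for $I\subset U$. Then $|\Sigma|\le\exp(\Lambda\Phi^*)$, where*
$$\Phi^*=(\dim V-1)L+8(N-2)L+|S|\log|S|+|U|\log|U|+\sum_j\log(1/\rho_j).$$

*Proof.* Let $\bar{\mathbf a}_j$ be the class of $\mathbf a_j$ modulo the span of the vectors indexed by $S$. It is nonzero for $j\in U$. Each $\mathbf x\in\Sigma$ has $\sum_{j\in U}x_j\bar{\mathbf a}_j=0$. Split this sum into minimal vanishing subsums, with index sets $U_1,\dots,U_p$ of sizes $n_i\ge2$, and fix this partition.

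Then $\mathbf x_{U_i}$ is a nondegenerate point of the space $V_i$ of relations among the $\bar{\mathbf a}_j$, $j\in U_i$. Moreover $\rho$ restricts to a weighting of $V_i$. By induction there are at most $\exp(\Lambda\Phi(V_i))$ possibilities for this point.

Fix these points, with representatives $\mathbf x^{(i)}$, and write $\mathbf x_{U_i}=y_i\mathbf x^{(i)}$. Put $\mathbf b_i=\sum_{j\in U_i}x_j^{(i)}\mathbf a_j$. Then $(\mathbf x_S,y_1,\dots,y_p)$ is a nondegenerate point of the space $V_0$ of relations among the $\mathbf a_j$ $(j\in S)$ and the $\mathbf b_i$. These points again form a $d$-admissible set, with $N_0=|S|+p<N$ coordinates. So there are at most $\exp(\Lambda\Phi(V_0))$ of them.

The $\mathbf b_i$ are nonzero and lie in the span of the vectors indexed by $S$. The weights $(1-1/q)\rho_j$ on $S$ and $q^{-2}$ on the $p$ new indices therefore form a weighting of $V_0$. The sum of the logarithms of their reciprocals is at most $\sum_{j\in S}\log(1/\rho_j)+2+2pL$. Further,
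$$\sum_{i=0}^p(\dim V_i-1)\le\dim V-1,\qquad (N_0-2)+\sum_{i=1}^p(n_i-2)=N-2-p,$$
and $N_0\log N_0\le|S|\log|S|+p(L+1)$.

The number of partitions with given sizes is at most $\exp(|U|\log|U|-\sum n_i\log n_i)$. So given $n_1,\dots,n_p$, the number of $\mathbf x$ is at most
$$\exp\bigl(\Lambda(\Phi^*-5pL+p+2)\bigr)\le q^{-2p}\exp(\Lambda\Phi^*).$$
There are at most $q^p$ choices of the sizes. Summation over $p\ge1$ completes the proof. ∎

Put $\nu(I)=m-\operatorname{rk}(J\setminus I)$. We call $V$ *stable* if $\nu(I)\le m(|I|/N)^2$ for all $I\subset J$.

**Lemma 5.4.** *Proposition 5.1 holds for $V$ if $V$ is not stable.*

*Proof.* Suppose the optimal weighting is not constant. Take for $S$ the set where it is smallest. This set is tight, so Lemma 5.3 applies, and $\Phi^*\le\Phi(V)$.

Otherwise the optimal weighting is $m/N$. Choose a nonempty $U$ maximizing $\nu(U)/|U|^2$. The maximum exceeds $m/N^2$, so $S=J\setminus U$ is nonempty. For $I\subset U$,
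$$\operatorname{rk}(S\cup I)-\operatorname{rk}S=\nu(U)-\nu(U\setminus I)\ge\nu(U)\,|I|/|U|.$$
So Lemma 5.3 applies with the weights $m/N$ on $S$ and $\nu(U)/|U|$ on $U$. Since $|U|^2/\nu(U)\le N^2/m$, we again have $\Phi^*\le\Phi(V)$. ∎

From now on $V$ is stable. Then $\operatorname{rk}I\ge m|I|/N$ for all $I$, and the optimal weighting is the constant $\rho=m/N$. The *connectivity* $\lambda(I)=\operatorname{rk}I+\operatorname{rk}(J\setminus I)-m$ satisfies
$$\lambda(I)=\operatorname{rk}I-\nu(I)\ge\tfrac12\operatorname{rk}I\qquad\text{for }|I|\le N/2. \tag{5.1}$$

Let $V'\subset V$ be a subspace of codimension $k$ that meets $\Sigma$. Denote its rank function by $\operatorname{rk}'$ and its optimal weighting by $\rho'$. The difference $\operatorname{rk}'I-\operatorname{rk}I$ is the dimension of the image of $V\cap\overline{\mathbb Q}^I$ in $V/V'$. So it is nondecreasing in $I$ and lies between $0$ and $k$. Lemma 5.2, applied to the smallest value of $\rho'$, gives $\rho'_j\ge\rho$ for all $j$.

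Put $S=\{j:\rho'_j\le2\rho\}$ and $U=J\setminus S$, and define the *gain*
$$g(V')=kL+\sum_j\log\frac{\rho'_j}{\rho}+|S|\log\frac N{|S|}+|U|\log\frac N{|U|},$$
where a term belonging to an empty set is $0$. We have $kL\le g(V')\le3NL$. If $k\ge1$, then
$$|\Sigma\cap V'|\le\exp\bigl(\Lambda(\Phi(V)-g(V'))\bigr). \tag{5.2}$$
Indeed, if $S$ or $U$ is empty, this is the induction hypothesis for $V'$. Otherwise it is Lemma 5.3 for $V'$, which applies because $S$ is tight.

## 6. Heights of subspaces

We shall use the usual volume estimate. In a normed space of dimension $\le d$, a set of diameter $\le Dt$ has at most $(1+2D)^d$ points with mutual distances $>t$. Consequently
$$\text{it is a union of at most }(1+4D)^d\text{ sets of diameter}\le t. \tag{6.1}$$
Through the map $\alpha\mapsto(\log\|\alpha\|_v)_v$, this applies to numbers in a coset of a group of rank $\le d$.

A nonzero vector of a subspace $W$ is *elementary* if its support is minimal. The elementary vectors supported in $I$ span $W\cap\overline{\mathbb Q}^I$.

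**Lemma 6.1.** *Let $W\subset\overline{\mathbb Q}^M$ be spanned by vectors of height $\le t$, where $t\ge\log M$. Then all elementary vectors of $W$ and of $W^\perp$ have height $\le2Mt$.*

*Proof.* The Plücker vector of $W$ has height at most $Mt+\log M!$. By Cramer's rule, the nonzero coordinates of an elementary vector of $W$ or $W^\perp$ are, up to signs and a common factor, Plücker coordinates of $W$. ∎

For $\mathbf x\in\Sigma$ and $t\ge q$, let $V(\mathbf x,t)$ be the span of the nonzero $\mathbf y\in V$ with $h(\mathbf y/\mathbf x)\le t$. Put $g(\mathbf x,t)=g(V(\mathbf x,t))$. A subset of $\Sigma$ of diameter $\le t$ containing $\mathbf x$ lies in $V(\mathbf x,t)$. Also, $\mathbf x^{-1}V(\mathbf x,t)$ is spanned by vectors of height $\le t$.

## 7. Numbers with many small relations

The *height of a linear relation* is the height of its vector of coefficients. In the following lemma it is essential that the number of sets does not depend on $q$.

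**Lemma 7.1.** *Let $2\le f\le q$ and $t\ge q$. Let $X\subset\overline{\mathbb Q}^*$ be a finite set of diameter $\le2^qt$ in a coset of a group of rank $\le d$. Suppose that any $f+1$ elements of $X$ satisfy a nontrivial linear relation of height $\le t$. Then $X$ is a union of at most $f^{14d}$ sets of diameter $\le2q^4t$.*

*Proof.* Passing to a maximal separated subset, we may assume that $h(\alpha/\alpha')>q^4t$ for distinct $\alpha,\alpha'\in X$. We must show that $|X|\le f^{14d}$. Let $F$ be a number field containing $X$ and the coefficients of the relations.

We first claim that for every nonempty $X'\subset X$ there are numbers $\epsilon_v\ge0$ with $\sum_v\epsilon_v\le4qt$ such that
$$\text{for each }v,\ \log\|\alpha\|_v\text{ varies by at most }2\epsilon_v\text{ on some subset of }X'\text{ of size}\ge f^{-3}|X'|. \tag{7.1}$$
Choose $\alpha_0,\dots,\alpha_f\in X'$ independently and uniformly, and put $\delta_v=\min_{i\ne j}|\log\|\alpha_i/\alpha_j\|_v|$. Take a relation of height $\le t$ among them, and let $\boldsymbol\beta$ be its vector of nonzero coefficients. At each place the two largest terms have equal absolute value, up to a factor $f$ in the archimedean case. Hence
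$$\sum_v\delta_v\le h(\boldsymbol\beta)+h(\boldsymbol\beta^{-1})+\log f\le2qt.$$
Put $\epsilon_v=2\,\mathbb E\delta_v$. Then $\delta_v\le\epsilon_v$ with probability at least $1/2$. So $|\log\|\alpha_0/\alpha_1\|_v|\le\epsilon_v$ with probability at least $1/(f(f+1))\ge f^{-3}$. Fixing a suitable $\alpha_1$ gives (7.1).

Let $\mathcal U$ be the real span of the vectors $(\log\|\alpha/\alpha'\|_v)_v$ with $\alpha,\alpha'\in X$, normed by $\|u\|_1=\sum_v|u_v|$. We may assume $\dim\mathcal U=d\ge1$. By Lewis's lemma [13], we can identify $\mathcal U$ with Euclidean $\mathbb R^d$ so that
$$u_v=\omega_v\langle\theta_v,u\rangle,\qquad|\theta_v|=1,\qquad\omega_v\ge0,\qquad\sum_v\omega_v=1,\qquad\sum_v\omega_v\theta_v\theta_v^{T}=d^{-1}\mathrm{Id}.$$
(Write $u_v=\langle\ell_v,u\rangle$ and maximize $\det M$ subject to $\sum_v|M\ell_v|=1$. The last identity is the Lagrange condition.) By Cauchy's inequality, $\|u\|_1\le|u|/\sqrt d$.

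Start with $X'=X$ and the matrix $G=\mathrm{Id}$. As long as $\operatorname{tr}G^{-1}>2d/q$, perform the following step. Take the $\epsilon_v$ belonging to $X'$. The places with $\epsilon_v>4q^2t\,\omega_v$ have total $\omega$-weight at most $1/q$. The numbers $\theta_v^TG^{-1}\theta_v$ are at most $1$, and their $\omega$-mean exceeds $2/q$. So there is a place $v$ with
$$\omega_v>0,\qquad\epsilon_v\le4q^2t\,\omega_v,\qquad\theta_v^TG^{-1}\theta_v>1/q.$$
Replace $X'$ by the subset in (7.1) for this $v$, and $G$ by $G+q^2\theta_v\theta_v^T$. From then on, all differences $u$ coming from $X'$ satisfy $|\langle\theta_v,u\rangle|\le8q^2t$.

Each step multiplies $\det G$ by more than $q$. After $i$ steps we thus have $q^i\le\det G\le(1+iq^2/d)^d$, which is false for $i=3d$. So the process stops after fewer than $3d$ steps, and then $|X'|\ge f^{-9d}|X|$.

At that point the eigenvectors of $G$ with eigenvalue $\le2$ span a space $\mathcal U_0$ of dimension at most $4d/q$. Write a difference coming from two distinct elements of $X'$ as $u=u_0+u_1$, with $u_0\in\mathcal U_0$ and $u_1\perp\mathcal U_0$. Then
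$$|u_1|^2\le u^T(G-\mathrm{Id})u\le3d\,q^2(8q^2t)^2,$$
so $\|u_1\|_1\le14q^3t$. It follows that $t<\|u_0\|_1\le2^{q+2}t$. The volume estimate in $\mathcal U_0$ gives $|X'|\le(1+2^{q+3})^{4d/q}\le2^{5d}$. Hence $|X|\le f^{14d}$. ∎

## 8. Clusters of solutions

We first show that two solutions which nearly agree in a few coordinates do so outside a set of small rank. We need Tutte's linking theorem [14] in the following form.

*If $I_0,Z\subset J$ are disjoint, there is a set $D\subset J\setminus(I_0\cup Z)$ with this property: modulo the span of the vectors indexed by $D$, the spans of those indexed by $I_0$ and by $Z$ intersect in a space of dimension $\min\{\lambda(I):I_0\subset I\subset J\setminus Z\}$.*

**Lemma 8.1.** *Let $t\ge q$, and let $I_0$ be an independent set of $4k+1$ indices. Let $\mathbf x,\mathbf x'$ represent points of $\Sigma$ such that $V(\mathbf x,t)$ and $V(\mathbf x',t)$ have codimension $\le k$ in $V$. Suppose $h(x'_j/x_j)\le t$ for $j\in I_0$. Then $Z=\{j:h(x'_j/x_j)>q^4t\}$ has rank at most $4k$.*

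*Proof.* Suppose $\operatorname{rk}Z>4k$. By (5.1), applied to $I$ or to its complement, $\lambda(I)>2k$ whenever $I_0\subset I\subset J\setminus Z$. Take $D$ from Tutte's theorem. Modulo the span of the vectors indexed by $D$, choose bases $I_1\subset I_0$ of $I_0$ and $Z_1\subset Z$ of $Z$.

For a subspace $W$, let $\widetilde W$ be the projection of $W\cap\overline{\mathbb Q}^{I_1\cup Z_1\cup D}$ to the coordinates $I_1\cup Z_1$. Then $\dim\widetilde V>2k$. Moreover, a nonzero vector of $\widetilde V$ has a nonzero coordinate both in $I_1$ and in $Z_1$.

Put $W=\mathbf x^{-1}V(\mathbf x,t)$ and $W'=\mathbf x'^{-1}V(\mathbf x',t)$. The spaces $\mathbf x\widetilde W$ and $\mathbf x'\widetilde W'$ have codimension $\le k$ in $\widetilde V$, so their intersection is nonzero. Hence the system
$$\boldsymbol\beta\in\widetilde W,\qquad\boldsymbol\beta'\in\widetilde W',\qquad\beta_j=(x'_j/x_j)\beta'_j\quad(j\in I_1)$$
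has a nonzero solution. By Lemma 6.1, $\widetilde W$ and $\widetilde W'$ are spanned by vectors of height $\le2qt$, and so they are defined by equations of height $\le4q^2t$. Applying Lemma 6.1 once more, in at most $2q$ variables, we obtain a solution with $h(\boldsymbol\beta,\boldsymbol\beta')\le16q^3t$.

The vectors $\mathbf x\boldsymbol\beta$ and $\mathbf x'\boldsymbol\beta'$ of $\widetilde V$ agree on $I_1$, so they are equal. They are nonzero at some $j\in Z_1$. For this $j$ we get $h(x'_j/x_j)=h(\beta_j/\beta'_j)\le q^4t$, a contradiction. ∎

The next result is the main step. It says that the cost of shrinking a cluster is controlled by the gain.

**Proposition 8.2.** *Let $t\ge q$ and let $\gamma\ge1$ be an integer. Let $\Sigma'\subset\Sigma$ have diameter $\le P^2t$, and suppose $g(\mathbf x,t)\le\gamma L$ for all $\mathbf x\in\Sigma'$. Then $\Sigma'$ is a union of at most $q^{c_5\gamma(d+1)}$ sets of diameter $\le Pt$.*

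*Proof.* We subdivide $\Sigma'$ several times, working within one class after each subdivision. For a point $\mathbf x$, the symbols $\operatorname{rk}'$, $\rho'$ and $U$ refer to $V(\mathbf x,t)$. This space has codimension $\le\gamma$ in $V$.

*Step 1.* Let $l_j$ be the least integer $l\ge1$ with $\rho'_j\le2^l\rho$. Thus $U=\{j:l_j\ge2\}$. The bound on the gain gives
$$\binom N{|U|}\le q^\gamma,\qquad\sum_{j\in U}(l_j-1)\le\gamma\log_2q.$$
So there are at most $(N+1)q^\gamma$ possibilities for $U$, and then at most $q^\gamma$ for the $l_j$. Fix them, and put $S_l=\{j:l_j\le l\}$.

*Step 2.* If $m>4\gamma$, choose an independent set $I_0$ of $4\gamma+1$ indices. Otherwise let $I_0$ consist of one index. Normalize all points so that one fixed coordinate in $I_0$ equals $1$. By (6.1), subdivide into at most $(1+4P^2)^{5\gamma d}$ classes in which the values of each $x_j$, $j\in I_0$, have diameter $\le t$.

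Fix a point $\mathbf x^0$ of the class. For $\mathbf x$ in the class, let $Z$ consist of all $j$ for which $\mathbf a_j$ lies in the span of the $\mathbf a_i$ with $h(x_i/x_i^0)>q^4t$. Then $\operatorname{rk}Z\le4\gamma$, by Lemma 8.1 or because $m\le4\gamma$. So there are at most $(N+1)^{4\gamma}$ possibilities for $Z$. Fix $Z$. For $j\notin Z$, the values of $x_j$ now have diameter $\le2q^4t$.

*Step 3.* Put $Z_l=Z\cap S_l$. For each $\mathbf x$ choose $B\subset Z$ such that, for every $l$, the set $B_l=B\cap S_l$ is a basis of $Z_l$ with respect to $\operatorname{rk}'$. Then $|B|\le\operatorname{rk}Z+\gamma\le5\gamma$, so there are at most $(N+1)^{5\gamma}$ possibilities for $B$. Fix $B$. Subdivide into at most $(1+4P^2)^{5\gamma d}$ classes in which the values of each $x_b$, $b\in B$, have diameter $\le t$.

*Step 4.* Consider one such class, with a fixed member $\mathbf x^1$. For $j\in Z$, let $f_j\ge1$ be the largest number of values of $x_j$ in the class that satisfy no nontrivial linear relation of height $\le q^3t$. For $j\notin Z$ put $f_j=1$. We claim that
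$$\sum_{j\in I}f_j\le|B_l|\qquad\text{for every $\operatorname{rk}$-basis $I$ of }Z_l. \tag{8.1}$$

Define $\pi(\mathbf u)=\sum_{b\in B_l}u_bx^1_b\mathbf a_b$. Let $j\in Z_l$ and let $\mathbf x$ be in the class. If $j\notin B_l$, there is an elementary vector of $\mathbf x^{-1}V(\mathbf x,t)$ supported in $B_l\cup\{j\}$ and nonzero at $j$. It has height $\le2qt$. Since $h(x_b/x_b^1)\le t$ for $b\in B$, we obtain
$$x_j\mathbf a_j=\pi(\mathbf u)\quad\text{for some }\mathbf u\text{ with }h(1,\mathbf u)\le3qt.$$
This is clearly true for $j\in B_l$ as well.

For each $j\in I$, take $f_j$ values as in the definition of $f_j$, together with their vectors $\mathbf u$. If (8.1) fails, some $|B_l|+1$ of these vectors are linearly dependent. By Cramer's rule there is a dependence of height at most $(q+1)3qt+q\log q\le q^3t$. Apply $\pi$ to it. As the $\mathbf a_j$ with $j\in I$ are independent, the terms belonging to each $j$ sum to zero. This contradicts the choice of the values, and (8.1) follows. In particular $f_j\le q$.

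*Step 5.* Choose the basis $I$ of $Z_l$ so that it contains a basis of each set $\{j\in Z_l:f_j>s\}$, $s=1,2,\dots$. Each of these sets has rank at least $\rho$ times its size. Summing over $s$ and using (8.1), we get
$$\rho\sum_{j\in S_l}(f_j-1)\le\sum_{j\in I}(f_j-1)\le\operatorname{rk}'Z_l-\operatorname{rk}Z_l\le\operatorname{rk}'S_l-\operatorname{rk}S_l\le\sum_{j\in S_l}(\rho'_j-\rho). \tag{8.2}$$
Here $\operatorname{rk}'$ and $\rho'$ belong to $\mathbf x^1$, and the last inequality uses Lemma 5.2.

Since $u-1\le2\log u$ on $[1,2]$, the case $l=1$ yields
$$\sum_{j\in S_1}\log f_j\le2\sum_{j\in S_1}\log(\rho'_j/\rho).$$
For $l\ge2$, let $n_l$ be the number of $j$ with $l_j=l$. By (8.2), the sum of the corresponding $f_j$ is at most $2^lN$. Using the concavity of the logarithm twice, and summing over the $l$ with $n_l>0$, we find
$$\sum_{j\in U}\log f_j\le\sum_{l\ge2}n_l\log4^l+\sum_{l\ge2}n_l\log\frac{2^{-l}N}{n_l}\le4\sum_{j\in U}\log\frac{\rho'_j}\rho+|U|\log\frac N{|U|}.$$
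Altogether, $\sum_j\log f_j\le4g(\mathbf x^1,t)\le4\gamma L$.

*Step 6.* If $j\in Z$ and $f_j=1$, the values of $x_j$ have diameter $\le q^3t$. If $f_j\ge2$, Lemma 7.1 with $q^3t$ in place of $t$ splits them into at most $f_j^{14d}$ sets of diameter $\le2q^7t$. We obtain at most $\prod_jf_j^{14d}\le q^{56\gamma d}$ subclasses, each of diameter at most $2q^8t\le Pt$. Multiplying the numbers of classes from all the steps proves the proposition. ∎

## 9. Large solutions

We quote Theorem 1.2 of Evertse and Ferretti [8], combined with their description (1.7) of the exceptional subspace.

**Proposition 9.1.** *Let $\ell\ge2$ and $0<\delta\le1$, and let $F$ be a number field. For each place $v$, let $L^{(v)}_1,\dots,L^{(v)}_\ell$ be distinct forms among $Y_1,\dots,Y_\ell,Y_1+\dots+Y_\ell$, and let $c_{1v},\dots,c_{\ell v}$ be reals with sum $0$. Assume $\sum_v\max_ic_{iv}\le1$, and that $L_i^{(v)}=Y_i$ and $c_{iv}=0$ for almost all $v$.*

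*Then there are a nonempty set $I\subset\{1,\dots,\ell\}$ and at most $10^52^{2\ell}\ell^{10}\delta^{-2}\log(6\ell/\delta)$ reals $Q_i>1$ with the following property. If $Q\ge1$ and $\mathbf y\in F^\ell$ satisfy $\sum_{j\in I}y_j\ne0$ and*
$$\prod_v\max_i\|L_i^{(v)}(\mathbf y)\|_vQ^{-c_{iv}}\le Q^{-\delta}, \tag{9.1}$$
*then $Q<\ell^{1/\delta}$ or $Q_i\le Q<Q_i^{\delta^{-1}\log6\ell}$ for some $i$.*

**Lemma 9.2.** *Let $2\le M\le q$. Let $X$ be a finite set of points with $M$ coordinates, such that each ratio $x_i/x_j$ ranges in a group of rank $\le d$. Suppose that every $\mathbf x\in X$ has $h(\mathbf x)\ge1$ and satisfies an equation $\sum z_jx_j=0$ without vanishing proper subsums, where $h(\mathbf z)\le h(\mathbf x)/(4M)$. Then the heights $h(\mathbf x)$ lie in at most $q^{c_6M(d+1)}$ intervals of the form $[\tau,2\tau]$.*

*Proof.* For $M=2$ we would have $h(\mathbf x)=h(\mathbf z)$, so $X$ is empty. Let $\ell=M-1\ge2$, normalize $x_M=1$, and put $\xi_{jv}(\mathbf x)=\log\|x_j\|_v/h(\mathbf x)$. These vectors lie in a space of dimension $\le Md$, and their norm $\sum_v\max_j|\xi_{jv}|$ is at most $2M$. By (6.1), they fall into at most $(1+64M^2)^{Md}$ classes of diameter $\le1/(4M)$.

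Fix a class and a member $\xi$ of it. Then $\sum_v\xi_{jv}=0$ for each $j$, and $\sum_v\max_j\xi_{jv}=1$. For each $v$, omit an index at which $\xi_{jv}$ is largest, taking the index $M$ when all $\xi_{jv}$ vanish. Let $\bar\xi_v$ be the mean of the remaining $\ell$ values, so that $\sum_v\bar\xi_v=-1/\ell$.

To each remaining index $j$ attach the number $c_{jv}=(\xi_{jv}-\bar\xi_v)/2$ and the form $Y_j$, where $Y_M=Y_1+\dots+Y_\ell$. These data satisfy the hypotheses of Proposition 9.1. For $\mathbf x$ in the class, take $y_j=z_jx_j$ and $Q=\exp(2h(\mathbf x))$. The logarithm of the product in (9.1) is at most
$$h(\mathbf z)+\frac{h(\mathbf x)}{4M}-\frac{h(\mathbf x)}\ell\le-\frac{h(\mathbf x)}{2M}.$$
So (9.1) holds with $\delta=1/(4M)$. No subsum $\sum_{j\in I}y_j$ vanishes, and the lemma follows from Proposition 9.1. ∎

For $\mathbf x\in\Sigma$, let $T(\mathbf x)$ be the least number $T$ of the form $qP^i$, $i=0,1,\dots$, with $V(\mathbf x,T)=V$.

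**Lemma 9.3.**

(i) *The set of $\mathbf x\in\Sigma$ with $T(\mathbf x)\le T$ has diameter at most $PT$.*

(ii) *Let $k\ge1$. Consider the $\mathbf x\in\Sigma$ for which $T(\mathbf x)\ge qP^2$ and $V(\mathbf x,T(\mathbf x)/P^2)$ has codimension $\le k$ in $V$. On these points, $T(\mathbf x)$ takes at most $q^{c_7k(d+1)}$ values.*

*Proof.* (i) Let $\mathbf x,\mathbf x'$ be two such points, and put $\mathbf z=\mathbf x'/\mathbf x$. For an elementary vector $\mathbf b$ of $V$, Lemma 6.1 bounds $h(\mathbf b/\mathbf x)$ and $h(\mathbf b/\mathbf x')$ by $2qT$. So $h(z_i/z_j)\le4qT$ for $i,j$ in the support of $\mathbf b$. These supports connect $J$, since otherwise $V$ would be a direct sum along a partition of $J$ and would have no nondegenerate point. Hence $h(\mathbf z)\le4q^3T\le PT$.

(ii) Let $T_0$ be the minimum of $T$ on $\Sigma$. After dividing $V$ and $\Sigma$ by a point where it is attained, we may assume that this point is $(1,\dots,1)$. Then $V$ is spanned by vectors of height $\le T_0$, and the ratios $x_i/x_j$ range in groups of rank $\le d$.

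Discarding two values, consider a point $\mathbf x$ as in (ii) with $T=T(\mathbf x)\ge P^2T_0$, and put $t=T/P^2$. Since $V(\mathbf x,T/P)\ne V$, we have $h(\mathbf x^{-1})>T/(2P)$. So some ratio $x_i/x_j$ has height greater than $T/(2qP)$.

Let $\mathbf b$ be an elementary vector of $V^\perp$, with support $I$. Then $h(\mathbf b)\le2qT_0\le2qt$, and the projection of $V$ to $\overline{\mathbb Q}^I$ is the hyperplane $\sum b_jy_j=0$. The projection $W$ of $\mathbf x^{-1}V(\mathbf x,t)$ to $\overline{\mathbb Q}^I$ therefore has codimension $\le k+1$. It contains $(1,\dots,1)$. Each elementary vector $\boldsymbol\beta$ of $W$ has height $\le2qt$, has at most $k+2$ nonzero coordinates, and satisfies $\sum\beta_jb_jx_j=0$. Split the nonzero terms of each such sum into minimal vanishing subsums.

The index sets $R$ of these subsums, taken over all $\mathbf b$ and $\boldsymbol\beta$, connect $J$. Otherwise there would be a proper nonempty $I'\subset J$ with $\sum_{j\in I'}\beta_jb_jx_j=0$ for all $\mathbf b$ and $\boldsymbol\beta$. By linearity $\sum_{j\in I'}b_jx_j=0$ for all $\mathbf b$, which means $\mathbf x_{I'}\in V$.

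Consequently, using also (i), some $R$ satisfies
$$T/(2q^2P)<h(\mathbf x_R)\le PT. \tag{9.2}$$
The coefficients $\beta_jb_j$ of the corresponding subsum have height at most $4qt\le h(\mathbf x_R)/(4q)$. There are at most $(N+1)^{k+2}$ sets $R$. For each of them, Lemma 9.2 confines $h(\mathbf x_R)$ to $q^{c_6(k+2)(d+1)}$ intervals $[\tau,2\tau]$. By (9.2), each interval accounts for at most three values of $T$. ∎

## 10. Small solutions

The next lemma needs neither stability nor admissibility.

**Lemma 10.1.** *A finite set $\Sigma'$ of nondegenerate points of a subspace of $\overline{\mathbb Q}^J$ with diameter $\le q^{-6}$ has at most $q^{3N}$ elements.*

*Proof.* It suffices to show that some ratio $x_i/x_j$, $i\ne j$, is constant on a subset of size $\ge q^{-3}|\Sigma'|$. If $N=2$, that subset is a single point. If $N>2$, we merge the two coordinates and apply induction on $N$.

Put $\eta=q^{-3}$. We may assume $(1,\dots,1)\in\Sigma'$, so that $h(\mathbf x)$ and $h(\mathbf x^{-1})$ are at most $\eta^2$ on $\Sigma'$. Let $\sum b_jx_j=0$ be a nontrivial equation holding on $\Sigma'$, and let $F$ be a number field containing all the data. We write $\mathbb E_\sigma$ for the mean over the embeddings $\sigma:F\to\mathbb C$, and $\mathbb E_{\mathbf x}$ for the mean over $\Sigma'$. Put
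$$\theta_j=\frac{\sigma x_j}{|\sigma x_j|},\qquad\delta=\log\frac{\max_j|\sigma x_j|}{\min_j|\sigma x_j|},\qquad\mu_{ij}=\mathbb E_{\mathbf x}\,\theta_i\bar\theta_j.$$
Then $\mathbb E_\sigma\delta\le2\eta^2$. Scaling so that $\max_j|\sigma x_j|=1$, we have $|\theta_j-\sigma x_j|\le\min(1,\delta)$. Hence
$$\Bigl|\sum_j\sigma(b_j)\theta_j\Bigr|^2\le N\delta\sum_j|\sigma b_j|^2.$$
Take the mean over $\mathbf x$, expand the square, and use Cauchy's inequality. This gives $(\sum_{i\ne j}|\mu_{ij}|^2)^{1/2}\ge1-N\,\mathbb E_{\mathbf x}\delta$. After taking the mean over $\sigma$, we find a pair $i\ne j$ with
$$\mathbb E_\sigma|\mu_{ij}|^2\ge1/(2q^2). \tag{10.1}$$

For $\mathbf x,\mathbf x'\in\Sigma'$ put $\zeta=(x_i/x_j)/(x'_i/x'_j)$, so that $h(\zeta)\le\eta^2$. Write $\sigma\zeta=e^u\phi$ with $u$ real and $|\phi|=1$, and put $w=|1-(1-\eta)\phi|$. From $w^2=\eta^2+(1-\eta)|1-\phi|^2$ we get $w\ge\eta$ and $|1-\phi|\le(1+\eta)w$. Therefore
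$$|1-\sigma\zeta|\le\max(1,e^u)\,(|1-\phi|+|u|)\le\max(1,e^u)\,(1+\eta+|u|/\eta)\,w.$$
If $\zeta\ne1$, the product formula for $1-\zeta$ yields
$$\mathbb E_\sigma\log w\ge-h(\zeta)-\eta-2h(\zeta)/\eta\ge-4\eta.$$
If $\zeta=1$, then $\log w=-3L$. On the other hand, for each $\sigma$,
$$\mathbb E_{\mathbf x,\mathbf x'}\log w=-\sum_{s\ge1}\frac{(1-\eta)^s}s\bigl|\mathbb E_{\mathbf x}(\theta_i\bar\theta_j)^s\bigr|^2\le-\tfrac12|\mu_{ij}|^2.$$
Let $p$ be the proportion of pairs with $\zeta=1$. With (10.1) we obtain $1/(4q^2)\le4\eta+3pL$, whence $p\ge q^{-3}$. The most frequent value of $x_i/x_j$ has frequency at least $p$. ∎

Normalizing one coordinate to be $1$ and applying (6.1) to each of the others, we deduce:

**Corollary 10.2.** *A subset of $\Sigma$ of diameter $\le qP^2$ has at most $q^{c_8N(d+1)}$ elements.*

## 11. Proof of Proposition 5.1

By Lemma 5.4 we may assume that $V$ is stable. By Lemma 9.3(i) and Corollary 10.2, at most $q^{c_8N(d+1)}$ points of $\Sigma$ have $T(\mathbf x)\le qP$.

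Now let $T(\mathbf x)=T=qP^\kappa$ with $\kappa\ge2$. For $1\le i\le\kappa$ put
$$t_i=T/P^i,\qquad\gamma_i=\lceil g(\mathbf x,t_i)/L\rceil.$$
Since $V(\mathbf x,t_i)\ne V$, we have $1\le\gamma_i\le3N$ and $g(\mathbf x,t_i)\ge\gamma_iL/2$.

Let $s$ be the least index with $2\le s\le\kappa$ and $\gamma_s\le2\gamma_{s-1}$. If it exists, we say that $\mathbf x$ is of the *first kind*. Otherwise $\mathbf x$ is of the *second kind*, and we put $s=\kappa$. Call $(\gamma_1,\dots,\gamma_s)$ the *type* of $\mathbf x$, and put $\gamma=\gamma_1+\dots+\gamma_s$. There are at most $2^\gamma$ types with a given sum $\gamma$.

Fix a kind and a type. By Lemma 9.3(ii) with $k=\gamma_2$, there are at most $q^{c_7\gamma(d+1)}$ possible values of $T$. For each of them, the points in question form a set of diameter $\le PT=P^2t_1$. Apply Proposition 8.2 successively with $t=t_1,\dots,t_s$, which is possible because $Pt_i=P^2t_{i+1}$. We conclude that the points of this kind and type are covered by at most $q^{c_9\gamma(d+1)}$ subsets, each with a constant value of $T$ and with diameter at most $Pt_s=t_{s-1}$.

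For the first kind, $\gamma_i>2\gamma_{i-1}$ for $2\le i<s$, so $\gamma\le4\gamma_{s-1}$. Each covering set lies in $V(\mathbf x,t_{s-1})$ for any of its points $\mathbf x$, and this subspace has gain at least $\gamma L/8$. By (5.2), the number of points of the first kind is therefore at most
$$\exp(\Lambda\Phi(V))\sum_{\gamma\ge1}\bigl(2q^{c_9(d+1)-\Lambda/8}\bigr)^\gamma.$$
This is at most $\frac12\exp(\Lambda\Phi(V))$ if $c_4$ is large enough.

For the second kind, $\gamma\le2\gamma_s\le6N$, and each covering set has diameter $\le qP$. By Corollary 10.2, the points of the second kind and those with $T(\mathbf x)\le qP$ together number at most $q^{c_{10}N(d+1)}$. Since $N\ge3$, we have $\Phi(V)\ge8(N-2)L\ge NL$. So this number too is at most $\frac12\exp(\Lambda\Phi(V))$ if $c_4$ is large enough.

This completes the induction. Proposition 5.1 follows, and with it Theorems 2.1, 1.1 and 1.2. ∎
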